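# Misiurewicz parameters and stability for arbitrary polynomial-like maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bianchi proved that, in a family of polynomial-like maps of large topological degree, Misiurewicz parameters lie in the support of the bifurcation current. He deduced that several notions of stability are equivalent. We remove the degree hypothesis from both theorems. We also prove that the equilibrium measure of every polynomial-like map has strictly positive Lyapunov exponents and varies continuously in holomorphic families.

## 1. Introduction

A *polynomial-like map* is a proper holomorphic map $f:U\to V$ of degree $d\ge2$, where $U\Subset V\Subset\mathbb C^k$ are open and $V$ is convex. Dinh and Sibony [DS1] constructed its equilibrium measure $\mu$, whose support $J$ is the Julia set. We write $L$ for the sum of the Lyapunov exponents of $\mu$.

Let $f(\lambda,z)=(\lambda,f_\lambda(z))$ be a holomorphic family of such maps over a connected complex manifold $M$, as in [Bi]. Let $C$ be its critical set, and put $P_n=f^n(C)$ and $P=\bigcup_{n\ge1}P_n$. The function $L(\lambda)$ is plurisubharmonic (psh), and $dd^cL$ is the *bifurcation current*.

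A parameter $\lambda_0$ is *Misiurewicz* if there are an integer $n$ and a repelling periodic point $\sigma(\lambda)$, holomorphic on a connected neighbourhood of $\lambda_0$, such that $\sigma(\lambda_0)\in J_{\lambda_0}$ and the graph of $\sigma$ meets $P_n$ over $\lambda_0$ without being contained in $P_n$.

### Previous results

A map has *large topological degree* if $d^*_{k-1}<d$, where $d^*_{k-1}$ is the maximal growth rate of the mass of positive closed $(1,1)$-currents under push-forward. This fails whenever an invariant hypersurface is mapped to itself with degree $d$. The simplest example is $(z,w)\mapsto(z^2+\lambda,2w)$.

Berteloot, Bianchi and Dupont [BBD] built the stability theory for endomorphisms of $\mathbb P^k$. Bianchi [Bi, Theorems A and C] proved Theorems 1 and 2 below for families of large topological degree. The theory was developed further in [BBr], [BR] and [BBu]. Its most complete form is due to Bianchi, Ji and Xie [BJX], and includes the motion of all repelling cycles in $J$. These stability theorems all concern $\mathbb P^k$ or assume large topological degree.

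For a single map, Dinh and Sibony [DS1] proved equidistribution of preimages and of repelling cycles, and non-negativity of the exponents, *assuming* that the normalized postcritical volumes are summable. They obtained this summability, and strict positivity, for large topological degree. Continuity of $\lambda\mapsto\mu_\lambda$ was also known under that hypothesis [DS2], [Ph].

### New results

No hypothesis on dynamical degrees is made in this paper.

**Theorem 1.** *In every holomorphic family of polynomial-like maps, every Misiurewicz parameter belongs to $\operatorname{supp}dd^cL$.*

Let $\mathcal J(M)$ be the compact space of holomorphic maps $\gamma:M\to\mathbb C^k$ with $\gamma(\lambda)\in J_\lambda$ for all $\lambda$. We identify maps with their graphs, and put $\mathcal F\gamma(\lambda)=f_\lambda(\gamma(\lambda))$ and $e_\lambda(\gamma)=\gamma(\lambda)$.

An *equilibrium lamination* is a set $\mathcal L\subset\mathcal J(M)$ of pairwise disjoint graphs avoiding the grand orbit of $C$, such that $\mathcal F:\mathcal L\to\mathcal L$ is $d$-to-one and $\mu_\lambda(e_\lambda\mathcal L)=1$ for all $\lambda$.

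**Theorem 2.** *For every holomorphic family of polynomial-like maps, the following are equivalent.*

1. *$L$ is pluriharmonic.*
2. *There is no Misiurewicz parameter.*
3. *Near each parameter there is a holomorphic graph $\gamma(\lambda)\in U_\lambda$ avoiding $P$.*

*If $M$ is simply connected, they are also equivalent to each of the following.*

4. *There is an equilibrium lamination.*
5. *Asymptotically all $J$-cycles move holomorphically. That is, there are sets $\mathcal P_n\subset\mathcal J(M)$ of $d^n+o(d^n)$ fixed points of $\mathcal F^n$ such that, for each compact $E\subset M$, all but $o(d^n)$ of them are repelling at every parameter of $E$.*

**Theorem 3.** *The following hold for all polynomial-like maps.*

(a) *$d^{-n}(f^n)^*\delta_a\to\mu$ for every $a\in V\setminus P$.*

(b) *In a holomorphic family, $\lambda\mapsto\mu_\lambda$ is weakly continuous.*

(c) *The smallest Lyapunov exponent $\chi$ of $\mu$ is strictly positive.*

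(d) *Let $\mathrm{Rep}_n$ be the set of repelling fixed points of $f^n$ in $J$. Then $d^{-n}\sum_{x\in\mathrm{Rep}_n}\delta_x\to\mu$. For each $\delta>0$, all but $o(d^n)$ of these points satisfy $\big|\frac1n\log|\operatorname{Jac}f^n(x)|-L\big|<\delta$.*

Two refinements known for large topological degree are not claimed here: the exponential gap in postcritical volume [Bi, Theorem B], and the statement that *every* repelling $J$-cycle stays repelling in a stable family [BBu], [BJX].

### Method

We first show that the summability assumed in [DS1] always holds. With the inverse branch method of Briend–Duval and Dinh–Sibony, this gives Theorem 3.

For Theorem 1, Bianchi shows that a Misiurewicz parameter makes the postcritical volume grow faster than $(d-\varepsilon)^n$ along a subsequence. Without the gap $d^*_{k-1}<d$, this does not give a contradiction, and we need growth of the exact order $d^n$. We keep his geometric idea of intersecting a postcritical hypersurface with inverse images of a tube. To count these without exponential loss, we construct a free semigroup of inverse branches satisfying an exact renewal identity (§5). We then choose its generators at random on shrinking parameter discs (§6).

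## 2. Notation and standard facts

Locally in the parameter we may shrink the ranges so that $V_\lambda=V$ is fixed, all $U_\lambda$ lie in one compact set $W\subset V$, and $f$ has bounded derivatives. This changes neither $\mu_\lambda$ nor the postcritical set in the new range. For a single map, $C$, $P_n$ and $P$ denote the corresponding subsets of $V$. If $B$ is a ball, $tB$ is the concentric ball with $t$ times its radius.

Counting preimages with multiplicity, put
$$\Lambda\varphi(z)=\frac1d\sum_{f(x)=z}\varphi(x),\qquad u=\log|\operatorname{Jac}f|,\qquad h_n(z)=\prod_{f^n(x)=z}\operatorname{Jac}f(x).$$
The function $h_n$ is holomorphic, also in $\lambda$, and its zero set is $P_n$. Moreover,
$$\Lambda^nu=d^{-n}\log|h_n|,\qquad h_{n+j}(z)=\prod_{f^j(x)=z}h_n(x).\tag{2.1}$$

We use the following facts, valid for all polynomial-like maps ([DS1], [DS2]; see also [Bi, §2]).

* $\Lambda$ preserves continuity and plurisubharmonicity, also jointly in $(\lambda,z)$.
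* $d^{-n}(f^n)^*\theta\to\mu$ for every absolutely continuous probability measure $\theta$ on $V$.
* $\mu$ is mixing, $f^*\mu=d\cdot\mu$, and $f^{-1}(J)=J$.
* If $\varphi$ is psh on $U$ and $\mu$-integrable, then $\Lambda^n\varphi\to\int\varphi\,d\mu$ in $L^1_{\rm loc}(V)$.
* $L=\int u\,d\mu\ge\frac12\log d$.
* $f^n$ has $d^n$ fixed points, counted with multiplicity.

Since $\int\Lambda^nu\,d\mu=L>-\infty$, we have $\mu(P)=0$, and hence $\mu(C)=0$.

An *inverse branch of order $n$* on a ball is a holomorphic map $g$ with $f^n\circ g=\mathrm{id}$. It satisfies $\mu(g(E))=d^{-n}\mu(E)$ for Borel subsets $E$ of the ball. Two branches of the same order that agree at one point are equal.

## 3. Summability and inverse branches

**Lemma 3.1.** *Let $\varphi$ be psh and bounded above on $U$, with $\int\varphi\,d\mu>-\infty$. For $E\Subset V$ and $N\ge1$,*
$$\sum_{n>N}\|dd^c\Lambda^n\varphi\|_E\le c\Big(\max_W\Lambda^N\varphi-\int\varphi\,d\mu\Big),$$
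*where $c$ depends only on $E,W,V$. The right side tends to $0$ as $N\to\infty$.*

*Proof.* Put $s_n=\sup_V\Lambda^n\varphi$. All preimages lie in $W$, so
$$\int\varphi\,d\mu\le s_{n+1}\le\max_W\Lambda^n\varphi\le s_n.$$
The psh functions $v\le0$ on $V$ with $\max_Wv\ge-1$ form a bounded subset of $L^1_{\rm loc}(V)$. By homogeneity, every psh $v\le0$ satisfies $\|dd^cv\|_E\le c\,|\max_Wv|$. Taking $v=\Lambda^n\varphi-s_n$ gives
$$\|dd^c\Lambda^n\varphi\|_E\le c\,(s_n-s_{n+1}).$$
Now sum over $n>N$. The last assertion follows from Hartogs' lemma. ∎

We apply this to $\varphi=u$ and $\varphi=|z|^2$, and write
$$R_n=dd^c\Lambda^nu,\qquad S_n=dd^c\Lambda^n|z|^2.$$
In a family, $\max_W\Lambda_\lambda^N\varphi$ is upper semicontinuous in $\lambda$. For either choice of $\varphi$ we therefore get:

**(U)** *Suppose $\lambda\mapsto\int\varphi\,d\mu_\lambda$ is continuous at $\lambda_0$. For each $\varepsilon>0$ there are $N$ and a neighbourhood of $\lambda_0$ on which $\sum_{n>N}\|dd^c\Lambda_\lambda^n\varphi\|_E<\varepsilon$.*

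The next lemma is the inverse branch argument of [BD2], [DS1], [DS2], which uses an extension theorem of Sibony–Wong [SW]. We include the proof to show that it needs no degree hypothesis.

**Lemma 3.2.** *There are $\kappa,c>0$, depending only on $k$ and $d$, such that for $B(a,r)\Subset V$ the number of inverse branches of order $n$ on $B(a,\kappa r)$ is at least*
$$\Big(1-c\,r^{2-2k}\sum_{j\ge1}\|R_j\|_{B(a,r)}\Big)d^n.$$

*Proof.* Choose $a'\notin P$ very close to $a$. At $a'$ there are $d^j$ germs of inverse branches of order $j$. Let $\Delta$ be the intersection of $B(a',r/2)$ with a complex line through $a'$.

Call the identity germ *$\Delta$-good*. Inductively, call $g$ $\Delta$-good if $f\circ g$ is $\Delta$-good and its continuation along $\Delta$ omits $P_1$. Then $g$ also continues along $\Delta$, because $f$ is a covering over $V\setminus P_1$.

Let $Z_j(\Delta)$ be the number of zeros of $h_j|_\Delta$, with multiplicity. By (2.1), at most $Z_j(\Delta)$ good germs of order $j-1$ have a continuation meeting $P_1$. Hence the proportion of germs of order $n$ that are not $\Delta$-good is at most $d\sum_jd^{-j}Z_j(\Delta)$. By Crofton's formula, the mean of this over all lines is at most a constant times $r^{2-2k}\sum_j\|R_j\|_{B(a,r)}$. By Markov's inequality, at least the stated number of germs are good on half of the lines or more. Let $g$ be such a germ.

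There is $c_k$ such that every homogeneous polynomial $H$ satisfies $\sup_{|z|=1}|H|\le c_k^{\deg H}\sup_E|H|$ whenever $E$ has at least half the measure of the unit sphere. This follows from the $L^1$ compactness of normalized quasi-psh functions on $\mathbb P^{k-1}$. Cauchy's estimates on the good discs then show that the Taylor series of all $g_j=f^{n-j}\circ g$ converge on $B(a',r/(2c_k))$.

By induction on $j$, we have $g_j\in U$ and $f\circ g_j=g_{j-1}$ on this whole ball. Indeed, the set near whose points this holds is open and nonempty, and it is closed because $f$ is proper. Take $\kappa=1/(4c_k)$. ∎

**Proposition 3.3.** *Let $a\in V\setminus P$ and $\varepsilon>0$. For every sufficiently small ball $B$ centred at $a$, the sets $\mathcal B_n$ of inverse branches of order $n$ on $4B$ satisfy, for all $n\ge1$,*
$$\#\mathcal B_n\ge(1-\varepsilon)d^n,\qquad d^{-n}\sum_{g\in\mathcal B_n}\big(\operatorname{diam}g(2B)\big)^2\le c_B\|S_n\|_{4B}.\tag{3.1}$$
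*Here $c_B$ depends only on $B$. If $f=f_{\lambda_0}$ and $L$ is continuous at $\lambda_0$, then (3.1) holds, with the same $B$, for all $\lambda$ near $\lambda_0$.*

*Proof.* Fix $B(a,r_0)\Subset V$. By Lelong's monotonicity, for $r<r_0$,
$$r^{2-2k}\sum_{j>N}\|R_j\|_{B(a,r)}\le r_0^{2-2k}\sum_{j>N}\|R_j\|_{B(a,r_0)}.$$
Use Lemma 3.1 to choose $N$ making the right side small. For small $r$, the functions $h_1,\dots,h_N$ have no zero on $\overline{B(a,r)}$, so $R_1,\dots,R_N$ vanish there. Lemma 3.2 gives the first inequality. If $L$ is continuous at $\lambda_0$, these choices are uniform in $\lambda$ by (U).

For the second inequality, note that $S_n\ge d^{-n}\sum_{g\in\mathcal B_n}dd^c|g|^2$ on $4B$. The mean value inequality bounds $\sup_{2B}\|Dg\|^2$ by a constant times $\int_{4B}\|Dg\|^2$. ∎

Let $F=f^\ell$ and $q=d^\ell$. Call an inverse branch $g$ of $F^n$ on $2B$ *$\eta$-small* if $\operatorname{diam}F^i(g(2B))\le\eta$ for $0\le i<n$. A branch of $F^j$ equals $F^{n-j}\circ g$ for at most $q^{n-j}$ branches $g$ of $F^n$. So (3.1) with $\varepsilon=1/4$ and Markov's inequality give:

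**(S)** *If $c_B\sum_{j\ge\ell}\|S_j\|_{4B}\le\eta^2/4$, then for every $n$ the map $F^n$ has at least $q^n/2$ $\eta$-small branches.*

By Lemma 3.1, this applies for all large $\ell$.

## 4. Proof of Theorem 3

**(a)** Let $\varphi$ be bounded and Lipschitz. By (3.1), uniformly for $z\in B$,
$$|\Lambda^n\varphi(z)-\Lambda^n\varphi(a)|\le2\varepsilon\|\varphi\|_\infty+o(1).$$
The mean of $\Lambda^n\varphi$ over $B$ tends to $\int\varphi\,d\mu$, and $\varepsilon$ is arbitrary.

**(b)** Suppose $\lambda_j\to\lambda_0$ and $\mu_{\lambda_j}\to\nu$. By joint continuity of $\Lambda$, we have $f_{\lambda_0}^*\nu=d\cdot\nu$. By joint upper semicontinuity,
$$\int\Lambda^n_{\lambda_0}u\,d\nu\ge\limsup_jL(\lambda_j)\ge0.$$
Thus $\nu$ gives no mass to the postcritical set of $f_{\lambda_0}$. For continuous $\varphi$, part (a) and dominated convergence give
$$\int\varphi\,d\nu=\int\Lambda_{\lambda_0}^n\varphi\,d\nu\longrightarrow\int\varphi\,d\mu_{\lambda_0}.$$

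**(c)** Take $a\in J\setminus P$ and apply (S), with $\eta$ half the radius of $B$. Let $E_n$ be the union of the sets $g(B)$ over the $\eta$-small branches of $F^n$. Then $\mu(E_n)\ge\mu(B)/2>0$.

For these branches, Cauchy's estimate gives $\|D(F^i\circ g)\|\le1/2$ on $B$ for every $i<n$. So if $x\in E_{n_1}\cap\dots\cap E_{n_j}$ with $n_1<\dots<n_j$, the chain rule gives
$$\|(DF^{n_j}(x))^{-1}\|\le2^{-j}.$$
By Fatou's lemma, $\{n:x\in E_n\}$ has positive upper density for a set of $x$ of positive measure. By Oseledets' theorem, $\frac1n\log\|(DF^n(x))^{-1}\|\to-\ell\chi$ almost everywhere. Hence $\chi>0$.

**(d)** We follow the scheme of [BD1]. Take $a\in J\setminus P$ and $B$ as in Proposition 3.3. Put $\sigma_n=d^{-n}\sum_{g\in\mathcal B_n}\delta_{g(a)}$. Then $\sigma_{n+j}\le d^{-j}(f^j)^*\sigma_n$, so the masses $m_n$ of $\sigma_n$ decrease to some $m\ge1-\varepsilon$. Preimages of $a$ lie outside $P$, so by (a) the right side tends to $m_n\mu$ as $j\to\infty$. Every limit of $(\sigma_n)$ is therefore at most $m\mu$ and has mass $m$. Thus
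$$\sigma_n\to m\mu.\tag{4.1}$$

The functions $v_g=-\frac1n\log|\operatorname{Jac}g|$, for $g\in\mathcal B_n$, are pluriharmonic on $4B$ and bounded above by $\sup u$. By the ergodic theorem,
$$d^{-n}\sum_{g\in\mathcal B_n}\int_{2B}|v_g-L|\,d\mu\le\int\Big|\tfrac1n\log|\operatorname{Jac}f^n|-L\Big|\,d\mu\to0.$$
After discarding $o(d^n)$ branches, both $\operatorname{diam}g(2B)$ and $\int_{2B}|v_g-L|\,d\mu$ tend to $0$ uniformly in $g$. By Harnack's inequality the remaining $v_g$ are equicontinuous on $2B$. Hence they tend to $L$ uniformly on $J\cap\overline B$.

If $g(a)$ lies in a fixed compact subset of $B$ and $n$ is large, then $g$ is a contraction of $\overline B$ into $B$. Its fixed point $x=\lim_jg^j(a)$ belongs to $\mathrm{Rep}_n$ and is at distance $o(1)$ from $g(a)$. It satisfies $\frac1n\log|\operatorname{Jac}f^n(x)|=v_g(x)=L+o(1)$. Distinct branches give distinct points.

Let $\nu$ be a limit of the measures $d^{-n}\sum\delta_x$, summed over the points of $\mathrm{Rep}_n$ that satisfy the inequality in (d). By (4.1), $\nu\ge(1-\varepsilon)\mu$ on $B$. Such balls cover $J\setminus P$, and $\varepsilon$ is arbitrary, so $\nu\ge\mu$. Since $\#\mathrm{Rep}_n\le d^n$, both assertions follow. ∎

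## 5. A renewal identity for inverse branches

In this section $M$ is a disc centred at $0$ and $L$ is continuous at $0$. Let $a\in J_0$ lie outside the postcritical set of $f_0$. Take $B$ as in Proposition 3.3 with $\varepsilon=1/4$, and choose coordinates in which $B$ is the unit ball. Fix $0<\eta\le1/4$.

By Theorem 3(b), (U) and (S), there are an iterate $F=f^\ell$ of degree $q$, a disc $D\Subset M$ centred at $0$, and an integer $K$ such that, for all $\lambda\in D$ and all $n$,
$$\mu_\lambda(\tfrac12B)\ge2/K,\qquad F_\lambda^n\text{ has at least }q^n/2\ \ \eta\text{-small branches}.\tag{5.1}$$
In §§5–6, the order $|g|$ of a branch is counted with respect to $F$.

**Lemma 5.1.** *There is $A\ge2$ with the following property. If $\lambda\in D$ and $g$ is an inverse branch of $F_\lambda^n$ on $2B$, with $n\ge1$, then $g|_B$ extends to a holomorphic family of inverse branches of $F^n_{\lambda'}$ on $B$, for $|\lambda'-\lambda|<A^{-n}$, with values in $g(2B)$.*

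*Proof.* The points $(\lambda,F_\lambda^i(g(y)))$, for $i<n$ and $y\in2B$, stay in a fixed compact subset of the domain of $F$. By induction there are constants $A_0,\delta>0$ such that, if $A_0^n|\lambda'-\lambda|<\delta$, then $F_{\lambda'}^n\circ g$ is defined on $2B$ and is within $A_0^n|\lambda'-\lambda|$ of the identity.

Take $\delta$ small. For $z\in B$, Cauchy's estimate and the contraction principle give a unique $y\in\frac32B$ with $F_{\lambda'}^n(g(y))=z$. It is holomorphic in $(\lambda',z)$. The required family is $g(y)$. ∎

For each $n\ge1$, let $\Gamma_n\subset\mathbb C$ be any translate of the square grid of lines with mesh $A^{-n}/2$. A *cell of level $n$* is a component of $D\setminus(\Gamma_1\cup\dots\cup\Gamma_n)$. It is convex and has diameter less than $A^{-n}$.

Fix $\lambda\in D$ outside all the grids, and let $Q_1\supset Q_2\supset\cdots$ be its cells. Let $g$ be an inverse branch of $F_\lambda^n$ on $B$. Its *tail* of order $j$ is $F_\lambda^{n-j}\circ g$, for $1\le j\le n$.

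* The branch $g$ is *admissible* if, for each $j$, its tail of order $j$ extends to a holomorphic family of inverse branches on $Q_j\times B$ whose range in $\mathbb C^k$ has diameter at most $\eta$. We write $\operatorname{ran}g$ for the range of $g$ on $Q_n\times B$. The identity is admissible.
* A *return* is an admissible $r$ with $|r|\ge1$ and $\operatorname{ran}r\cap\frac12B\ne\emptyset$. Then $\operatorname{ran}r\subset\frac34B$.
* A *letter* is a return that is not of the form $g\circ r$ with $r$ a return, $g$ admissible and $|g|\ge1$.

Tails of admissible branches are admissible. If $g$ is admissible and $r$ is a return, then $g\circ r$ is admissible, because the cells are nested. If also $|g|\ge1$, then $\operatorname{ran}(g\circ r)\subset\operatorname{ran}g$. By (5.1) and Lemma 5.1, there are at least $q^n/2$ admissible branches of order $n$.

**Proposition 5.2.** *Distinct finite sequences of letters have distinct compositions. The set $\mathcal I$ of letters satisfies*
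$$\sum_{i\in\mathcal I}q^{-|i|}=1,\qquad\sum_{i\in\mathcal I}|i|\,q^{-|i|}\le K.$$

*Proof.* Let $\mathcal T$ be the set of admissible branches that are not of the form $g\circ r$ with $g$ admissible and $r$ a return. We claim that every other admissible branch is uniquely of the form $g\circ i$, with $g$ admissible and $i$ a letter.

For existence, write it as $g\circ r$ with $|r|$ minimal. Suppose $r=g'\circ r'$, with $r'$ a return, $g'$ admissible and $|g'|\ge1$. Then $g'$ is a return, since its range contains that of $r$. So $g\circ g'$ is admissible, which contradicts minimality.

For uniqueness, suppose $g\circ i=g'\circ i'$ with $|i|<|i'|$. Then $i'=(F_\lambda^{|g'|}\circ g)\circ i$, and the first factor is a tail of $g$. This is impossible for a letter. So $|i|=|i'|$, and then $i=i'$ and $g=g'$. This proves the claim. The first assertion follows by removing last letters one at a time.

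Next, the sets $g(\frac12B)$, for $g\in\mathcal T$, are pairwise disjoint. This is clear for equal orders. Suppose $g(z)=g'(z')$ with $|g|<|g'|$ and $z,z'\in\frac12B$. The tail $r=F_\lambda^{|g|}\circ g'$ sends $z'$ to $z$, so it is a return. The branches $g'$ and $g\circ r$ agree at $z'$, hence are equal. This contradicts $g'\in\mathcal T$. Taking $\mu_\lambda$-measures and using (5.1), we get
$$\sum_{g\in\mathcal T}q^{-|g|}\le K/2.$$

For $0<x<1$, let $G(x)$, $T(x)$ and $I(x)$ be the sums of $(x/q)^{|g|}$ over the admissible branches, over $\mathcal T$ and over $\mathcal I$. The claim gives $G=T+GI$. Also $\frac1{2(1-x)}\le G(x)<\infty$. Therefore
$$0\le1-I(x)=\frac{T(x)}{G(x)}\le K(1-x).$$
Letting $x\to1$ gives $I(1)=1$ and $I'(1)\le K$. ∎

The letters of order at most $n$, viewed as families over $Q=Q_n$, depend only on $Q_1,\dots,Q_n$. They do not depend on the point $\lambda\in Q$ or on the later grids. Call this finite set $\mathcal I(Q)$, and put
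$$t(Q)=1-\sum_{i\in\mathcal I(Q)}q^{-|i|}\ge0.$$
By Proposition 5.2, any nested cells $Q_1\supset\dots\supset Q_n$ of levels $1,\dots,n$ satisfy
$$\sum_{j\le n}t(Q_j)\le K,\qquad t(Q_n)\le\frac Kn,\qquad\sum_{i\in\mathcal I(Q_n)}|i|\,q^{-|i|}\le K.\tag{5.2}$$

## 6. Proof of Theorem 1

Suppose $\lambda_0$ is Misiurewicz and $L$ is pluriharmonic near $\lambda_0$. After restricting to a suitable disc, we may assume that $M$ is a disc centred at $\lambda_0=0$ and that $L$ is harmonic. We may also assume that, for some $n_0$, the function $h_{n_0}(\lambda,\sigma(\lambda))$ vanishes only at $0$, to some order $p\ge1$.

After shrinking $M$, there are a ball $O$ around $\sigma(0)$ and a holomorphic family $\phi_\lambda:O\to O$ of inverse branches of an iterate of $f_\lambda$, with $\phi_\lambda^j\to\sigma(\lambda)$ uniformly. Since $\mu_0(O)>0$, we can apply §5 with $B\subset O$ and
$$\eta<\tfrac14(12p)^{-p}.$$

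### Step 1. Vertical hypersurfaces

Call $\Pi(\lambda,z)$ *vertical over* the disc $D(c,\rho)$ if it is a monic polynomial in $\lambda$, of degree between $1$ and $p$, with coefficients holomorphic in $z\in B$ and with all roots in $D(c,\rho)$.

The functions $h_{n_0}(\lambda,\phi_\lambda^j(z))$ converge uniformly to $h_{n_0}(\lambda,\sigma(\lambda))$. By Rouché's theorem, for every small $r>0$ there are $n_1$ and a polynomial $\Pi_\emptyset$, vertical over $D(0,r)$, such that
$$\{\Pi_\emptyset=0\}\subset P_{n_1}.\tag{6.1}$$

**Lemma 6.1.** *Let $\Pi$ be vertical over $D(c,\rho)$. Let $g:D(c,2\rho)\times B\to\frac34B$ be holomorphic, with range of diameter at most $\eta$. Then there are $c'\in D(c,\rho)$ and $\Pi'$, vertical over $D(c',\rho/2)$, such that*
$$\Pi'(\lambda,z)=0\ \Longrightarrow\ \Pi(\lambda,g(\lambda,z))=0.$$

*Proof.* Normalize $c=0$ and $\rho=1$, so that $|\Pi|\le3^p$ on $D(0,2)\times B$. Fix $b$ in the range of $g$. Cauchy's estimate gives
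$$|\Pi(\lambda,g(\lambda,z))-\Pi(\lambda,b)|\le4\cdot3^p\eta<(4p)^{-p}.$$
Let $c'$ be a root of $\Pi(\cdot,b)$. Take the union of the discs of radius $1/(4p)$ around all these roots, and let $\Omega$ be the component containing $c'$. Then $\Omega\subset D(c',1/2)$, and $|\Pi(\cdot,b)|\ge(4p)^{-p}$ on $\partial\Omega$.

By Rouché's theorem, the number of zeros of $\lambda\mapsto\Pi(\lambda,g(\lambda,z))$ in $\Omega$ is independent of $z$ and lies between $1$ and $p$. Let $\Pi'$ be the monic polynomial with these zeros. ∎

Note that the doubled discs are nested: $D(c',\rho)\subset D(c,2\rho)$.

### Step 2. A random word

Fix integers $m$ and $n_*$ with $2^m\ge4A$ and $n_*\ge2K$. Choose $\Gamma_1,\dots,\Gamma_{n_*}$ avoiding $0$. Choose $r$ so small that $D(0,2r)$ lies in a cell of level $n_*$ and $16rA^{n_*}\le1$. Take $\Pi_\emptyset$ as in (6.1).

We construct the remaining grids together with a random word, which may be killed. A word $w=(i_1,\dots,i_s)$ of generation $s$ has order $|w|=\sum|i_j|$. It carries a disc $\Delta_w$ of radius $2^{-s}r$ and a polynomial $\Pi_w$ vertical over $\Delta_w$. Start from the empty word, with $\Delta_\emptyset=D(0,r)$. Pass from generation $s$ to generation $s+1$ as follows.

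*Choice of a grid.* This is done only when $s=jm$ with $j\ge1$. A uniformly random translate of the grid of level $n_*+j$ meets a given disc $2\Delta_w$ with probability at most
$$16\,r\,2^{-jm}A^{n_*+j}\le4^{-j}.$$
The process so far does not depend on this grid. By averaging, we can fix $\Gamma_{n_*+j}$ so that the words of generation $s$ for which it meets $2\Delta_w$ have total probability at most $4^{-j}$. Kill those words.

*Choice of a letter.* For each surviving $w$, the disc $2\Delta_w$ lies in a cell $Q$ of level $n_*+\lfloor s/m\rfloor$. By (5.2), $t(Q)\le1/2$. Append the letter $i\in\mathcal I(Q)$ with probability $q^{-|i|}/(1-t(Q))$. Apply Lemma 6.1 to $\Pi_w$ and $i$ to obtain $\Delta_{wi}$ and $\Pi_{wi}$.

The total probability of being killed is at most $1/3$. The cells used along a word are nested, and each level is used at most $m$ times. So (5.2) gives
$$\operatorname{Prob}(w)=q^{-|w|}\prod(1-t(Q))^{-1}\le e^{2mK}q^{-|w|}.\tag{6.2}$$

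Also by (5.2), each new letter has conditional expected order at most $2K$. By Markov's inequality, the process reaches generation $s$ with $|w|\le8Ks$ with probability at least $\frac23-\frac14>\frac13$.

Let $N_n$ be the number of words of order $n$, of any generation, that the process can produce. Summing (6.2) over the generations $1,\dots,s$ gives
$$\sum_{n\le8Ks}q^{-n}N_n\ge\tfrac13e^{-2mK}\,s\qquad(s\ge1).\tag{6.3}$$

### Step 3. Counting zeros

Write $g_w=i_1\circ\dots\circ i_s$, composed at a fixed parameter. Suppose $\Pi_w(\lambda,z)=0$. By induction, $\lambda$ lies in all the cells used to build $w$, and $\Pi_\emptyset(\lambda,g_w(\lambda,z))=0$. Hence $h_{n_1}(\lambda,g_w(\lambda,z))=0$.

Fix $z\in B$ outside the postcritical set of $f_0$. For each word $w$ of order $n$, choose a root $\lambda_w\in D(0,r)$ of $\Pi_w(\cdot,z)$.

The points $(\lambda_w,g_w(\lambda_w,z))$ are pairwise distinct. Indeed, suppose two words give the same point. Their compositions are then the same local inverse of $F^n$, so they agree at all nearby parameters. At a nearby parameter outside all the grids, both words are sequences of letters for that parameter. Proposition 5.2 shows that they are equal.

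By (2.1),
$$h_{n_1+\ell n}(\lambda,z)=\prod_{F_\lambda^n(x)=z}h_{n_1}(\lambda,x).$$
Each word contributes a holomorphic factor vanishing at $\lambda_w$. Words with the same $\lambda_w$ contribute different factors, and the other factors are locally bounded. Thus $h_{n_1+\ell n}(\cdot,z)$, which is nonzero at $0$, has at least $N_n$ zeros in $D(0,r)$, counted with multiplicity.

Let $L_n(\lambda)$ be the Lebesgue mean of $\Lambda_\lambda^{n_1+\ell n}u$ over $B$. With the normalization $dd^c\log|\lambda|=\delta_0$, we obtain
$$dd^cL_n\big(D(0,r)\big)\ge d^{-n_1}q^{-n}N_n.$$
The functions $L_n$ are subharmonic and uniformly bounded above. They converge to $L$ pointwise, hence in $L^1_{\rm loc}$. Since $L$ is harmonic, the left side tends to $0$. So $q^{-n}N_n\to0$, which contradicts (6.3). ∎

## 7. Proof of Theorem 2

The overall plan is that of [BBD] and [Bi]. Theorem 1 gives (1)⇒(2), and (4)⇒(3) is immediate.

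### 7.1. Three tools

The first is the uniqueness criterion of [BJX, §3].

**Lemma 7.1.** *If $\inf_n\|(Df_{\lambda_0}^n(x))^{-1}\|=0$, then at most one element of $\mathcal J(M)$ passes through $(\lambda_0,x)$.*

*Proof.* Suppose $\gamma\ne\gamma'$ both do. On a suitable disc through $\lambda_0$, we have $\gamma-\gamma'=vt^j+O(t^{j+1})$ with $v\ne0$ and $j\ge1$. The coefficient of $t^j$ in $\mathcal F^n\gamma-\mathcal F^n\gamma'$ is $Df_{\lambda_0}^n(x)v$. It is bounded in $n$ by Cauchy's estimate, a contradiction. ∎

**Lemma 7.2.** *Let $\psi_n$ be psh functions on a connected manifold, locally uniformly bounded above, with $\limsup\psi_n<0$ almost everywhere. Then $\limsup_n\max_E\psi_n<0$ for every compact $E$.*

*Proof.* The upper regularization of $\limsup\psi_n$ is psh or $-\infty$, and it is negative almost everywhere. By the maximum principle it is negative everywhere. Apply Hartogs' lemma. ∎

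**Lemma 7.3.** *Let $D\subset M$ be a small ball. Let $\nu_n$ be finitely supported probability measures on graphs $\gamma(\lambda)\in U_\lambda$ over $D$ that avoid $C$. Suppose $(e_\lambda)_*\nu_n\to\mu_\lambda$ for every $\lambda\in D$. Then every limit $\nu$ is carried by $\mathcal J(D)$ and satisfies $(e_\lambda)_*\nu=\mu_\lambda$. Moreover, $L$ is pluriharmonic on $D$.*

*Proof.* Limits exist by Montel's theorem, and the first assertions follow from the continuity of $e_\lambda$. By Hurwitz's theorem, a graph in $\operatorname{supp}\nu$ either avoids $C$ or is contained in it. The second case has measure zero, because $\mu_\lambda$ does not charge the critical set. So
$$L(\lambda)=\int u(\lambda,\gamma(\lambda))\,d\nu(\gamma)$$
is a finite-valued average of pluriharmonic functions that are uniformly bounded above. It is therefore pluriharmonic. ∎

### 7.2. Proof of (2)⇒(3)

We need a hyperbolic subset of $J$ that is not contained in $P$. In [Bi] this comes from an entropy bound that uses $d^*_{k-1}<d$. We use Zariski closures instead.

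Consider first the single map $f_{\lambda_0}$. Take $a\in J\setminus P$ and $B$ as in Proposition 3.3. Let $\mathcal S$ be the set of inverse branches $2B\to\frac14B$ of all orders. They are $\frac14$-contractions on $B$. By (3.1) and (4.1), their fixed points are dense in $J\cap\frac14B$.

For finite nonempty $\Phi\subset\mathcal S$, let $E_\Phi\subset J$ be the limit set of this system of contractions. Let $X_\Phi$ be the smallest analytic subset of $B$ containing $E_\Phi$.

*The set $X_\Phi$ is a manifold of pure dimension.* It is invariant under $\Phi$, because $g^{-1}(X_\Phi)\supset E_\Phi$ for $g\in\Phi$. Every nonempty closed $\Phi$-invariant set contains $E_\Phi$, so $X_\Phi$ has no proper nonempty invariant analytic subset. The maps in $\Phi$ are open embeddings, so the top-dimensional part of $X_\Phi$ is invariant and thus equals $X_\Phi$. The singular locus is invariant too, since a germ contained in a smooth germ of the same dimension equals it. Hence the singular locus is empty.

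*If $\dim X_\Phi$ is maximal, then $E_\Phi\not\subset P$.* Suppose otherwise. By Baire's theorem, some $P_n$ contains the image of $E_\Phi$ under a composition of elements of $\Phi$. Applying an iterate of $f$, we get $E_\Phi\subset P_{n'}$ for some $n'$. Hence $X_\Phi\subset P_{n'}$.

Let $b\in J$ be the fixed point of some $g_0\in\Phi$. The map $g_0$ sends the germ of $X_\Phi$ at $b$ onto itself. So there is a ball $O\subset\frac14B$ centred at $b$ with
$$g_0(O)\subset O,\qquad g_0^{-1}(X_\Phi)\cap O=X_\Phi\cap O.$$
Let $g\in\mathcal S$ have its fixed point $x$ in $O$. By maximality, the manifolds $X_\Phi\subset X_{\Phi\cup\{g\}}$ have the same germ at $b$. Thus $g_0^j(x)\in X_\Phi$ for large $j$, and so $x\in X_\Phi$. By density, $J\cap O\subset P_{n'}$. This contradicts $\mu(P)=0$.

Fix such a $\Phi$. For $\lambda$ in a small ball $D$ around $\lambda_0$, its elements extend to inverse branches that are uniform contractions of $\overline B$ into $B$. By Theorem 3(b), we may assume that $J_\lambda$ meets $B$ for all $\lambda\in D$. Each $\omega\in\Phi^{\mathbb N}$ then defines a graph
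$$\gamma_\omega(\lambda)=\lim_j\omega_{1,\lambda}\circ\dots\circ\omega_{j,\lambda}(a).$$
It belongs to $\mathcal J(D)$, since the limit does not depend on the starting point in $B$. It depends continuously on $\omega$, and it is repelling periodic when $\omega$ is periodic.

Choose $\omega$ with $(\lambda_0,\gamma_\omega(\lambda_0))\notin P$. If $\gamma_\omega$ met some $P_n$, then by Hurwitz's theorem a nearby periodic graph would meet $P_n$ without being contained in it. This would give a Misiurewicz parameter. So (2) implies that $\gamma_\omega$ avoids $P$.

### 7.3. Proof of (3)⇒(1) and (5)⇒(1)

Let $\gamma_0$ avoid $P$ over a ball $D$. Its preimage under $f^n$ consists of $d^n$ graphs avoiding $P\cup C$. By Theorem 3(a), the uniform measures $\nu_n$ on these graphs satisfy the hypotheses of Lemma 7.3. This gives (1).

Assume (5), and take the elements of $\mathcal P_n$ that are repelling over a small ball $D\Subset M$. They avoid $C$ over $D$, and they are disjoint there by Lemma 7.1. Their number is $d^n+o(d^n)$, so their values equidistribute by Theorem 3(d). Lemma 7.3 applies again.

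### 7.4. Proof of (3)⇒(4)

Let $Y_\lambda$ be the set of $x\in J_\lambda$ outside the grand orbit of the critical set for which $\|(Df_\lambda^n(x))^{-1}\|\to0$. Then $f_\lambda^{-1}(Y_\lambda)=Y_\lambda$.

For a simply connected open set $D\subset M$, let $\mathcal L(D)$ be the set of graphs with $\gamma(\lambda)\in Y_\lambda$ for all $\lambda\in D$. These graphs are disjoint by Lemma 7.1, and $\mathcal F$ is $d$-to-one on them. It remains to prove that $e_\lambda\mathcal L(M)$ has full measure.

First let $D$ be a ball as in §7.3, and let $\nu$ be a limit of the measures $\nu_n$ built from $\gamma_0$. For $\gamma\in\operatorname{supp}\nu$, each $\mathcal F^j\gamma$ is a limit of graphs avoiding $P$. By Hurwitz's theorem it either avoids a given $P_n$ or is contained in it. Since $\mu_\lambda$ does not charge the postcritical set, $\nu$-almost every $\gamma$ avoids the grand orbit of $C$.

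For such a $\gamma$, put
$$v_n(\lambda)=\tfrac1n\log|\operatorname{Jac}f_\lambda^n(\gamma(\lambda))|,$$
$$\psi_n(\lambda)=\tfrac1n\log\|(Df_\lambda^n(\gamma(\lambda)))^{-1}\|=\tfrac1n\log\big\|{\wedge}^{k-1}Df_\lambda^n(\gamma(\lambda))\big\|-v_n(\lambda).$$
The $v_n$ are pluriharmonic and uniformly bounded above, and the $\psi_n$ are psh.

By Fubini's theorem and Theorem 3(c), for $\nu$-almost every $\gamma$ we have $v_n\to L$ and $\psi_n\to-\chi<0$ at almost every parameter. By Harnack's inequality the $v_n$ are then locally uniformly bounded, so the $\psi_n$ are locally uniformly bounded above. Lemma 7.2 gives $\gamma\in\mathcal L(D)$.

Thus each $e_\lambda$ is injective on a Borel set of full $\nu$-measure. Following the graphs therefore defines isomorphisms of measure spaces $(J_\lambda,\mu_\lambda)\to(J_{\lambda'},\mu_{\lambda'})$ for $\lambda,\lambda'\in D$.

Now cover $M$ by countably many such balls and fix $\lambda_0$. There are countably many finite chains of these balls starting at $\lambda_0$, with junction points in a fixed countable dense set. So $\mu_{\lambda_0}$-almost every $x$ can be transported along all of these chains. By Lemma 7.1, consecutive graphs agree on the component of the overlap that contains the junction point.

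The germ through $x$ therefore continues along every path. Since $M$ is simply connected, it defines a graph $\gamma_x\in\mathcal L(M)$. The law $\nu$ of $\gamma_x$ satisfies $(e_\lambda)_*\nu=\mu_\lambda$ for all $\lambda\in M$. This proves (4).

### 7.5. Proof of (3)⇒(5)

Keep this global measure $\nu$. By Lemma 7.1 and Theorem 3(c), it is the only probability measure on $\mathcal J(M)$ that projects to $\mu_{\lambda_0}$.

By compactness, $e_{\lambda_0}(\operatorname{supp}\nu)=J_{\lambda_0}$. So each $x\in\mathrm{Rep}_n(\lambda_0)$ lies on a graph $\gamma_x\in\operatorname{supp}\nu$. By Lemma 7.1, $\mathcal F\gamma_x=\gamma_{f_{\lambda_0}(x)}$, so $\gamma_x$ is fixed by $\mathcal F^n$. By Hurwitz's theorem it avoids $C$. Let $\mathcal P_n$ be the set of these $d^n+o(d^n)$ graphs.

Suppose that, along a subsequence, at least $cd^n$ of them fail to be repelling somewhere on a compact set $E$, with $c>0$.

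The uniform measures on the orbits of the points of $\mathrm{Rep}_n(\lambda_0)$ are invariant, and their average tends to $\mu_{\lambda_0}$. This measure is ergodic, hence extremal. So all but $o(d^n)$ of the orbit measures lie in any given neighbourhood of $\mu_{\lambda_0}$. Using Theorem 3(d) as well, we can choose failing graphs $\gamma_n$ whose orbits at $\lambda_0$ equidistribute to $\mu_{\lambda_0}$, and for which
$$v_n(\lambda)=\tfrac1n\log|\operatorname{Jac}f_\lambda^n(\gamma_n(\lambda))|$$
satisfies $v_n(\lambda_0)\to L(\lambda_0)$.

By uniqueness of $\nu$, the $\mathcal F$-orbits of the $\gamma_n$ equidistribute to $\nu$. So for every $\lambda$, the orbit of $\gamma_n(\lambda)$ equidistributes to $\mu_\lambda$. Upper semicontinuity of $u$ gives $\limsup v_n\le L$. Both $v_n$ and $L$ are pluriharmonic, so Harnack's inequality and the maximum principle give $v_n\to L$ locally uniformly.

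Let $\operatorname{sr}$ denote the spectral radius. The functions
$$\psi_n(\lambda)=\tfrac1n\log\operatorname{sr}\big((Df_\lambda^n(\gamma_n(\lambda)))^{-1}\big)=\tfrac1n\log\operatorname{sr}\big({\wedge}^{k-1}Df_\lambda^n(\gamma_n(\lambda))\big)-v_n(\lambda)$$
are psh and locally uniformly bounded above. For each $N$, submultiplicativity bounds the first term on the right by the orbit average of $\frac1N\log\|{\wedge}^{k-1}Df_\lambda^N\|$. Letting $n\to\infty$ and then $N\to\infty$, we get at every parameter
$$\limsup\psi_n\le(L-\chi)-L<0.$$
By Lemma 7.2, $\psi_n<0$ on $E$ for large $n$. So $\gamma_n$ is repelling on all of $E$, a contradiction. This proves (5) and completes the proof of Theorem 2. ∎

## References

[BBD] F. Berteloot, F. Bianchi, C. Dupont, *Dynamical stability and Lyapunov exponents for holomorphic endomorphisms of $\mathbb P^k$*, Ann. Sci. Éc. Norm. Supér. 51 (2018), 215–262.

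[BBr] F. Berteloot, M. Brévard, *Ramification current, post-critical normality and stability of holomorphic endomorphisms of $\mathbb P^k$*, Fund. Math. 263 (2023), 253–270.

[BBu] F. Berteloot, X. Buff, *On the stability of holomorphic families of endomorphisms of $\mathbb P^k$*, arXiv:2501.07675.

[Bi] F. Bianchi, *Misiurewicz parameters and dynamical stability of polynomial-like maps of large topological degree*, Math. Ann. 373 (2019); arXiv:1612.02760.

[BJX] F. Bianchi, Z. Ji, J. Xie, *Equilibrium webs and stability for arbitrary families of endomorphisms of projective spaces*, arXiv:2611.06211.

[BR] F. Bianchi, K. Rakhimov, *Strong probabilistic stability in holomorphic families of endomorphisms of $\mathbb P^k(\mathbb C)$ and polynomial-like maps*, arXiv:2206.04165.

[BD1] J.-Y. Briend, J. Duval, *Exposants de Liapounoff et distribution des points périodiques d'un endomorphisme de $\mathbb{CP}^k$*, Acta Math. 182 (1999), 143–157.

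[BD2] J.-Y. Briend, J. Duval, *Deux caractérisations de la mesure d'équilibre d'un endomorphisme de $\mathbb P^k(\mathbb C)$*, Publ. Math. IHÉS 93 (2001), 145–159.

[DS1] T.-C. Dinh, N. Sibony, *Dynamique des applications d'allure polynomiale*, J. Math. Pures Appl. 82 (2003), 367–423.

[DS2] T.-C. Dinh, N. Sibony, *Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings*, in Lecture Notes in Math. 1998, Springer, 2010.

[Ph] N.-M. Pham, *Lyapunov exponents and bifurcation current for polynomial-like maps*, arXiv:math/0512557.

[SW] N. Sibony, P.-M. Wong, *Some results on global analytic sets*, in Lecture Notes in Math. 822, Springer, 1980.
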